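\documentclass[12pt,a4paper]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\z}{{\bf z}}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\h}{{\mathcal H}^{N-1}}
\newcommand{\mob}{\mathfrak m}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sg}{sign}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator*{\einf}{ess\,inf}
\DeclareMathOperator*{\esup}{ess\,sup}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
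\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Crystalline flow with nonlinear velocity law]{Crystalline curvature flow with arbitrary anisotropy and nonlinear velocity law}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the Cauchy problem for
\begin{equation*}
u_t=F\big(x,t,Du,\Div\partial_pW(x,Du)\big)\qquad\text{in }\R^N\times(0,T)\,,
\end{equation*}
where $W$ is merely convex in the gradient and $F$ is non-decreasing in its last variable. This includes the level set equation of the crystalline flow $V=-g(x,t,\nu,\kappa_\sigma)$. For nonsmooth $\sigma$ and $N\ge3$, that flow was known to be well posed when $\sigma$ is polyhedral or when $g$ is affine in the curvature.

We prove existence, uniqueness, comparison and stability without either restriction, and we allow the mobility and the surface tensions to depend on the position. The proof uses test functions that carry their own vector field. We also prove convergence of the Almgren--Taylor--Wang scheme for nonlinear laws and inhomogeneous crystalline perimeters, and we show that continuous solutions may fail to exist if the orientation of the facets depends on the position.
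\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the well-posedness of the problem
\begin{equation}\label{P}
\left\{\begin{array}{ll}
u_t=F(x,t,Du,\Div\z)\,,\quad \z\in\partial_pW(x,Du) & \text{ in }\R^N\times(0,T)\,,\\
u(x,0)=u_0(x)&\text{ in }\R^N\,,
\end{array}\right.
\end{equation}
where $N\ge2$, $u_0$ is bounded and uniformly continuous, $F$ is continuous and non-decreasing in its last variable, and $\partial_pW$ is the subdifferential of an energy density $W(x,p)$ which is convex in $p$. We assume no smoothness in $p$ and no structure on the set where $W$ fails to be differentiable.

For $W=|p|$ and $F=\Div\z+f$ the equation is the total variation flow. The case that motivates us is that of a positively one-homogeneous density $W=\sigma$ and $F(x,t,p,\kappa)=|p|\,g(x,t,p/|p|,\kappa)$. The sublevel sets of $u$ then move with outer normal velocity
\begin{equation}\label{law}
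V=-g(x,t,\nu,\kappa_\sigma)\,,
\end{equation}
where $\nu$ is the outer normal and $\kappa_\sigma$ is the first variation of the surface energy $\int\sigma(x,\nu)\,d\h$. Such laws with nonsmooth $\sigma$ were proposed as models of crystal growth by Angenent and Gurtin \cite{AG} and by Taylor \cite{Ta}. When $\sigma$ is smooth, the level set method of \cite{CGG,ES} applies. When it is not, the evolving surfaces have facets. On a facet the Cahn--Hoffman field $\z$ is not determined by the normal, the curvature is nonlocal, and smooth functions can no longer serve as test functions.

Graphs in one variable and planar curves were treated by M.-H. Giga and Y. Giga \cite{GG1,GG2} for energies with isolated singular slopes or directions. In higher dimensions, after results on regular flows \cite{BN} and on convex sets \cite{BCCN}, two general theories were developed. The first, due to Giga and Po\v z\'ar \cite{GP1,GP2,GP3} and preceded by \cite{GGP}, uses faceted test functions. It admits nonlinear laws $g(\nu,\kappa+f(x,t))$, but $\sigma$ must be piecewise linear, because the test functions are built on the stratification of a polytope. The second, due to Chambolle, Morini, Novaga and Ponsiglione \cite{CMP,CMNP1,CMNP2}, uses a distributional inequality for the distance function. It admits every norm $\sigma$, but the law must be affine in the curvature, of the form $\mob(\nu)(\kappa+f(x,t))$. In both theories the anisotropy and the mobility are independent of $x$. We refer to the survey \cite{GP4} for a discussion of the two approaches and of their complementary restrictions.

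To the best of our knowledge, it has remained open whether \eqref{law} is well posed when neither restriction is imposed. For instance, neither theory covers $V=-\kappa_\sigma^3$ in $\R^3$ when the Wulff shape is a cylinder, or $V=-c(x)\kappa_\sigma$ when it is a cube. We give an affirmative answer. If $W$ and $F$ do not depend on $x$, we prove that \eqref{P} is well posed for \emph{every} convex $W$ and \emph{every} continuous $F$ that is non-decreasing in the last variable. For energies with linear growth, we also allow $W=\sum_ia_i(x)W_i(p)$ and a Lipschitz dependence of $F$ on $x$ (Theorems \ref{Teo-exist} and \ref{Teo-unic}, Corollary \ref{Cor-stab}).

The strategy comes from the work of Latorre and Segura de Le\'on \cite{LS} on the total variation flow with $L^1$-data. There, each test function comes with its own vector field, and the class of test functions is large enough to contain the approximate solutions. Uniqueness follows by testing an arbitrary solution against them, so one never has to compare two arbitrary solutions. Problem \eqref{P} is not in divergence form and has no $L^1$-contraction, so a different class is needed. We use semiconcave functions whose vector field satisfies a one-sided bound on its divergence. Two facts make this class suitable. First, near the maximum of the difference of a semiconvex and a semiconcave function, the first derivatives of the two almost agree, and the monotonicity of $\partial_pW$ orders the two divergences on a set of positive measure (Lemma \ref{Lem-comp}). Second, a suitable inf-convolution of the approximate solutions converges to a member of the class (Proposition \ref{Prop-key}). No facet has to be constructed at any stage.

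Several ingredients are borrowed from elsewhere. Comparison objects with a Cahn--Hoffman field appear in \cite{BN,GGP,GP1}, and the last two papers also use barriers built from the conjugate of $W$. One-sided distributional inequalities, and their stability under weak limits of the fields, are at the heart of \cite{CMP,CMNP2}. Inf-convolutions go back to \cite{LL,Je}, and their use to pass from viscosity to distributional inequalities to \cite{Is,JJ}.

The same test functions are barriers for the scheme of Almgren, Taylor and Wang \cite{ATW} and Luckhaus and Sturzenhecker \cite{LSt}. We deduce that the scheme converges to a unique limit, up to fattening. This was proved in \cite{CMNP1} for affine laws and anisotropies independent of $x$, and in \cite{CDM} for smooth inhomogeneous anisotropies. Our form of $W$ lets the surface tension of each family of facets vary in space but keeps their orientation fixed, and we show that a restriction of this kind is necessary. We do not treat boundary conditions, nor the forcing terms merely measurable in time that \cite{CMNP1} allows.

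Section 2 contains the assumptions and the known results that we use. Section 3 deals with smooth energies, and Section 4 with the two facts mentioned above. Existence is proved in Section 5, and uniqueness and comparison in Section 6. Sections 7 and 8 concern the geometric flow and its variational approximation. The counterexample is in Section 9.

\section{Preliminaries}

We fix here the notation and the hypotheses, and recall some standard tools.

\subsection*{Notation}

Throughout, $0<T<\infty$. The symbols $D$, $D^2$ and $\Div$ refer to the space variables, and $D_{x,t}$ is the full gradient. We write $BUC(\R^N)$ for the space of bounded uniformly continuous functions and $\|S\|$ for the operator norm of a matrix. The upper and lower semicontinuous envelopes of $u$ are $u^*$ and $u_*$. For a uniformly bounded sequence $v_n$, the relaxed limit $\liminf_*v_n(x,t)$ is the least limit of $v_{n_j}(x_j,t_j)$ along sequences $n_j\to\infty$ and $(x_j,t_j)\to(x,t)$. The greatest such limit is $\limsup^*v_n(x,t)$.

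\subsection*{Assumptions}

The energy density has the form
\begin{equation}\label{W}
W(x,p)=\sum_{i=1}^ma_i(x)W_i(p)\,,\qquad\text{and we set}\qquad \ov W(p)=\sum_{i=1}^mW_i(p)\,.
\end{equation}
Each $W_i\colon\R^N\to[0,\infty)$ is convex with $W_i(0)=0$. The coefficients $a_i\in C^1(\R^N)$ satisfy, for some constants $\alpha\ge1$ and $c_a\ge0$,
\begin{equation*}
\alpha^{-1}\le a_i\le\alpha\,,\qquad |Da_i|\le c_a\,,\qquad \Lip(Da_i)\le c_a\,.
\end{equation*}
We take $c_a=0$ when they are constant. The function $F(x,t,p,\kappa)$ is defined on $\R^N\times[0,T]\times\R^N\times\R$. It is non-decreasing in $\kappa$, and it is bounded and uniformly continuous on $\{|p|,|\kappa|\le R\}$ for every $R$.

We call the pair $(W,F)$ \textbf{admissible} if, in addition, one of the following holds.
\begin{itemize}
\item[(H)] \emph{Homogeneous case.} The $a_i$ are constant and $F$ does not depend on $x$.
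\item[(I)] \emph{Inhomogeneous case.} Each $W_i$ is Lipschitz and $\ov W(p)\to\infty$ as $|p|\to\infty$. For every $R$ there is $L_R$ such that
\begin{equation}\label{F1}
|F(x,t,p,\kappa)-F(y,t,p,\kappa')|\le L_R\big(|x-y|+|\kappa-\kappa'|\big)(1+|p|)
\end{equation}
for $|\kappa|,|\kappa'|\le R$. If $c_a=0$, this is required only for $\kappa=\kappa'$. Moreover, there is $L\ge1$ such that, whenever $\gamma:=L|x-y|\le1/2$,
\begin{equation}\label{F2}
\begin{aligned}
F(x,t,p,\kappa)&\le F(y,t,p,\kappa+\gamma|\kappa|)+\gamma(1+|p|)\,,\\
F(x,t,p,\kappa)&\ge F(y,t,p,\kappa-\gamma|\kappa|)-\gamma(1+|p|)\,.
\end{aligned}
\end{equation}
\end{itemize}
The change $u\mapsto-u$ replaces $(W,F)$ by $\big(W(x,-p),-F(x,t,-p,-\kappa)\big)$, which is again admissible. Hence each statement on supersolutions has a counterpart for subsolutions.

\begin{Remark}\rm
In case (H) the normalization $W\ge W(0)=0$ is no restriction, since subtracting an affine function from $W$ does not change $\Div\z$. In case (I), conditions \eqref{F1} and \eqref{F2} hold for $F=|p|\,g(x,t,p/|p|,\kappa)$ with
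\begin{equation*}
g=G\big(t,\nu,\,c(x,t,\nu)\kappa+f_1(x,t,\nu)\big)+f_2(x,t,\nu)\,.
\end{equation*}
Here $c,f_1,f_2$ are bounded, uniformly continuous and uniformly Lipschitz in $x$, with $\inf c>0$. The function $G$ is continuous, and it is non-decreasing and locally Lipschitz in its last variable, uniformly in $(t,\nu)$. Indeed, \eqref{F1} is clear and gives \eqref{F2} for $|\kappa|\le1$. For $|\kappa|\ge1$, moving from $x$ to $y$ changes $c\kappa+f_1$ by at most $C|x-y||\kappa|$, which is less than $c\gamma|\kappa|$ if $L$ is large.
\end{Remark}

\subsection*{Semiconcave functions}

A continuous function $\phi$ on an open subset of $\R^{N+1}$ is semiconcave if $D_{x,t}^2\phi\le CI$ in the sense of distributions for some constant $C$. It is semiconvex if $-\phi$ is semiconcave. We use the following facts (see \cite{CS} and \cite[Chapter 6]{EG}). A semiconcave function is locally Lipschitz and has a second order Taylor expansion at almost every point. The first and second derivatives of its mollifications converge almost everywhere to the coefficients of this expansion. If $\phi_n\to\phi$ locally uniformly, with a common constant $C$, then $D_{x,t}\phi_n\to D_{x,t}\phi$ almost everywhere.

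\subsection*{Viscosity solutions}

Let $\mathcal F(x,t,p,X)$ be continuous and non-decreasing in the symmetric matrix $X$. We use the usual notion of viscosity sub- and supersolution of $u_t=\mathcal F(x,t,Du,D^2u)$, see \cite{CIL}. The lower semicontinuous envelope of a locally bounded infimum of supersolutions is a supersolution. We also need Perron's method in the form that does not assume a comparison principle \cite[Section 2.4]{Gi}: if $\un w\le\ov w$ are bounded, $\un w^*$ is a subsolution and $\ov w_*$ is a supersolution, then there is $u$ with $\un w\le u\le\ov w$ such that $u^*$ is a subsolution and $u_*$ is a supersolution.

\section{Regular energies}

We begin with the approximating problems. The coefficients $a_i$ are kept fixed.

\begin{Definition}\label{def-approx}
Let $W^n=\sum_ia_iW_i^n$ with $W_i^n\colon\R^N\to\R$ convex, and let $F_n$ be continuous and non-decreasing in $\kappa$. We write $(W^n,F_n)\to(W,F)$ if $W_i^n\to W_i$ and $F_n\to F$ locally uniformly, and $\sup_n|F_n|$ is bounded on $\{|p|,|\kappa|\le R\}$ for every $R$.

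We write $(W^n,F_n,u_0^n)\to(W,F,u_0)$ if, moreover, the functions $u_0^n$ are uniformly bounded, have a common modulus of continuity and converge pointwise to $u_0$.

We say that $W^n$ is \textbf{regular} if each $W_i^n$ is smooth and $D^2W_i^n\ge c_nI$ for some $c_n>0$.
\end{Definition}

Regular approximations always exist. If $\varrho_n$ is a standard mollifier at scale $1/n$, one may take
\begin{equation}\label{moll}
W_i^n=W_i*\varrho_n+|p|^2/n\,.
\end{equation}
For regular $W^n$ we put $\ov W^n=\sum_iW_i^n$ and
\begin{gather*}
A_n(x,p)=\sum_ia_i(x)D^2W_i^n(p)\,,\qquad b_n(x,p)=\sum_iDa_i(x)\cdot DW_i^n(p)\,,\\
\K_n(x,p,X)=\tr\big(A_n(x,p)X\big)+b_n(x,p)\,.
\end{gather*}
Thus $\Div D_pW^n(x,D\phi)=\K_n(x,D\phi,D^2\phi)$ for smooth $\phi$, and the equation becomes
\begin{equation}\label{Pn}
u_t=F_n\big(x,t,Du,\K_n(x,Du,D^2u)\big)\qquad\text{in }\R^N\times(0,T)\,,
\end{equation}
which we understand in the viscosity sense. Since $0<A_n\le\alpha D^2\ov W^n$, for every $\delta>0$ and every $x$ we have
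\begin{equation}\label{trace}
X\le\big(\delta D^2\ov W^n(p)\big)^{-1}\quad\Longrightarrow\quad\tr\big(A_n(x,p)X\big)\le\alpha N/\delta\,.
\end{equation}
This bound does not depend on $n$, although $A_n$ may blow up as $n\to\infty$.

Given a datum $u_0^n$, let $\ov w_n$ be the infimum of all continuous supersolutions $w$ of \eqref{Pn} such that $w(x,t)\ge u_0^n(x)$ on $\R^N\times[0,T)$. Let $\un w_n$ be the supremum of all continuous subsolutions below $u_0^n$. A \textbf{Perron solution} is a function $u_n$ such that $\un w_n\le u_n\le\ov w_n$, $u_n^*$ is a subsolution and $u_{n*}$ is a supersolution.

\begin{Proposition}\label{Prop-perron}
Let $(W^n,F_n,u_0^n)\to(W,F,u_0)$ with $W^n$ regular. Then Perron solutions exist, and all of them satisfy
\begin{equation}\label{initial}
|u_n(x,t)-u_0^n(x)|\le\omega(t)\qquad\text{in }\R^N\times[0,T)\,.
\end{equation}
Here $\omega$ is continuous and non-decreasing, $\omega(0)=0$, and $\omega$ depends only on the sequence $(W^n,F_n)$ and on the common modulus of continuity of the data.
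\end{Proposition}

\begin{pf}
Fix $\eta\in(0,1]$. There is $P$, depending only on $\eta$ and the modulus, such that $|u_0^n(x)-u_0^n(y)|\le\eta+P|x-y|$. Then $f(x)=\inf_y\{u_0^n(y)+P|x-y|\}$ is $P$-Lipschitz and $u_0^n-\eta\le f\le u_0^n$. Let $J$ be the convex conjugate of $\delta\ov W^n$. It is smooth and superlinear, and $D^2J=(\delta D^2\ov W^n(DJ))^{-1}$. The function
\begin{equation*}
w(x)=\min_y\{f(y)+J(x-y)\}
\end{equation*}
is $P$-Lipschitz. We have $J(\xi)\ge P|\xi|-\delta\max_{|p|\le P}\ov W^n(p)$ and $J(\delta D\ov W^n(0))=-\delta\ov W^n(0)$. Hence $|w-f|\le\eta$ for some $\delta>0$ independent of $n$.

If a smooth function $\varphi$ touches $w$ from below at $x$, then $|D\varphi(x)|\le P$, and $\varphi$ also touches a translate of $J$ plus a constant. By \eqref{trace}, $\K_n(x,D\varphi,D^2\varphi)$ is bounded above independently of $n$ and $x$. Therefore $w+2\eta+C_\eta t$ is a supersolution for a constant $C_\eta\ge0$ independent of $n$, and it lies above $u_0^n$. It follows that
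\begin{equation*}
u_0^n\le\ov w_n\le u_0^n+\omega(t)\,,\qquad\omega(t)=\inf_{0<\eta\le1}(3\eta+C_\eta t)\,.
\end{equation*}
In the same way $u_0^n-\omega(t)\le\un w_n\le u_0^n$, after enlarging $C_\eta$. Perron's method concludes the proof.
\end{pf}

\section{Two auxiliary results}

We now define the test functions and prove the two facts on which the rest of the paper depends. Until the end of Section 8, $(W,F)$ is admissible.

\begin{Definition}\label{def-triple}
Let $Q\subset\R^N\times(0,T)$ be open. An \textbf{upper triple} $(\phi,\z,\lambda)$ on $Q$ consists of a bounded semiconcave function $\phi$ with $D_{x,t}\phi$ bounded, a field $\z\in L^\infty(Q;\R^N)$ and a function $\lambda\in L^\infty(Q)$ such that
\begin{equation*}
\z\in\partial_pW(x,D\phi)\quad\text{a.e. in }Q\,,\qquad\Div\z\le\lambda\quad\text{in }\mathcal D'(Q)\,.
\end{equation*}
A \textbf{lower triple} is defined likewise, with $\phi$ semiconvex and $\Div\z\ge\lambda$. In both cases we write
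\begin{equation*}
\E[\phi,\lambda]=\phi_t-F(x,t,D\phi,\lambda)\in L^\infty(Q)\,.
\end{equation*}
\end{Definition}

The first result replaces the ordering of Hessians at a contact point.

\begin{Lemma}\label{Lem-comp}
Let $(\phi,\z_\phi,\lambda_\phi)$ be an upper triple and $(\psi,\z_\psi,\lambda_\psi)$ a lower triple on $Q$. Assume that, for some $c<\sup_Q(\psi-\phi)$, the set $\{\psi-\phi>c\}$ is at positive distance from $\partial Q$. Then
\begin{equation*}
\einf_Q\E[\phi,\lambda_\phi]\le\esup_Q\E[\psi,\lambda_\psi]\,.
\end{equation*}
\end{Lemma}

\begin{pf}
Adding a constant to $\phi$, we may assume that the semiconvex function $w=\psi-\phi$ has supremum $0$. For small $s>0$, the ball of radius $2\sqrt s$ centred at any point of the nonempty open set $U_s=\{w>-s\}$ lies in $Q$. Starting from a point of $U_s$ where $w$ is differentiable, move a distance $\sqrt s$ in the direction of the gradient. This gives
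\begin{equation*}
0\ge-s+\sqrt s\,|D_{x,t}w|-Cs\,.
\end{equation*}
Given $\theta>0$, we can therefore fix $s$ so that $|D_{x,t}w|\le\theta$ a.e. in $U_s$.

We claim that $\lambda_\psi\le\lambda_\phi+\theta$ on a subset of $U_s$ of positive measure. Suppose not, and let $\zeta=(w+s)^+e^{-\gamma|x|}$ with $\gamma>0$. This function is a limit in $W^{1,1}$ of non-negative functions of $C_0^\infty(Q)$, so it can be used to test the inequalities for the divergences. We obtain
\begin{align*}
\theta\int_Q\zeta&\le\int_Q(\lambda_\psi-\lambda_\phi)\,\zeta\le-\int_Q(\z_\psi-\z_\phi)\cdot D\zeta\\
&\le-\int_{U_s}e^{-\gamma|x|}(\z_\psi-\z_\phi)\cdot(D\psi-D\phi)+\gamma\|\z_\psi-\z_\phi\|_\infty\int_Q\zeta\,.
\end{align*}
The first term in the last line is non-positive because $\partial_pW(x,\cdot)$ is monotone. Since $0<\int_Q\zeta<\infty$, a small $\gamma$ gives a contradiction, and the claim follows.

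Almost everywhere on the set given by the claim,
\begin{equation*}
\E[\phi,\lambda_\phi]\le\psi_t+\theta-F(x,t,D\phi,\lambda_\psi-\theta)\,,\qquad|D\phi-D\psi|\le\theta\,.
\end{equation*}
We conclude by letting $\theta\to0$ and using the uniform continuity of $F$.
\end{pf}

The second result turns approximate supersolutions into upper triples for the limit problem. We write $Q_\tau=\R^N\times(\tau,T-\tau)$.

\begin{Proposition}\label{Prop-key}
Let $(W^n,F_n)\to(W,F)$ with $W^n$ regular. Let $v_n$ be uniformly bounded lower semicontinuous supersolutions of \eqref{Pn}, and set $\un v=\liminf_*v_n$. Fix $\eta>0$ and $(x_0,t_0)\in\R^N\times(0,T)$. Then, for every sufficiently small $\tau\in(0,\eta)$, there is an upper triple $(\phi,\z,\lambda)$ on $Q_\tau$ such that
\begin{itemize}
\item[(a)] $\phi(x_0,t_0)\le\un v(x_0,t_0)$, and $\phi\le\limsup_nv_n$ in $Q_\tau$;
\item[(b)] $\phi(x,t)\ge\inf\{\un v(y,s):|y-x|\le\eta,\ |s-t|\le\tau\}$ in $Q_\tau$;
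\item[(c)] for a.e. $(x,t)\in Q_\tau$ and all $t'\in[0,T]$ with $|t'-t|\le2\tau$,
\begin{equation*}
\phi_t(x,t)\ge F\big(x,t',D\phi(x,t),\lambda(x,t)\big)-\eta\,.
\end{equation*}
\end{itemize}
In particular, $\E[\phi,\lambda]\ge-\eta$. Symmetrically, subsolutions give rise to lower triples.
\end{Proposition}

\begin{pf}
{\bf Step 1: Parameters.}
Let $M=2+2\sup_n\|v_n\|_\infty$. Put $\ell=1+\sum_i(1+\Lip W_i)$ in case (I), and $\ell=L=1$ in case (H). Set
\begin{equation*}
C_1=2\alpha N+1+c_a\ell\,,\qquad C_2=(c_a+3c_a^2+8\alpha^3Nc_a^2)\,\ell^2\,,\qquad\delta(s)=\delta_0e^{-\mu s}\,.
\end{equation*}
The number $\mu\ge0$ depends only on $W$ and $F$ and is specified in Step 5. With $q=M/\eta$, choose $\delta_0\in(0,1)$ so that
\begin{equation*}
\delta_0\sup_n\max_{|p|\le q}|\ov W^n(p)|\le\tfrac12\,,\qquad L\ell\delta_0\le\tfrac12\,,\qquad\mu\delta_0\le\tfrac\eta2\,.
\end{equation*}
Next choose $\epsilon>0$ so that $\epsilon q^2\le1$ and $\epsilon P\le\delta(T)$, where $P=\sqrt{2M/\epsilon}$. Put $\Lambda=2(C_1+C_2)/\delta(T)$. Finally, let $\tau$ be so small that $\tau<t_0<T-\tau$ and
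\begin{equation}\label{time}
|F(x,s,p,\kappa)-F(x,t',p,\kappa)|\le\tfrac\eta2\qquad\text{if }|s-t'|\le3\tau,\ |p|\le P,\ |\kappa|\le\Lambda\,.
\end{equation}
Passing to a subsequence, we may assume that $v_n(x_n,t_n)\to\un v(x_0,t_0)$ for some points $(x_n,t_n)\to(x_0,t_0)$. The symbol $\un v$ still denotes the relaxed limit of the whole sequence. In case (I), convexity and locally uniform convergence allow us to assume also that
\begin{equation}\label{lip}
\sum_i|DW_i^n(p)|\le\ell-1\qquad\text{for }|p|\le P\,.
\end{equation}

\smallskip
{\bf Step 2: Regularization.}
Consider the kernel
\begin{equation*}
J_n(\xi,s)=\max_p\Big\{p\cdot\xi-\delta(s)\ov W^n(p)-\frac\epsilon2|p|^2\Big\}\,.
\end{equation*}
It is smooth. The maximum is attained at $p=D_\xi J_n(\xi,s)$, and
\begin{equation}\label{kernel}
\xi=\delta D\ov W^n(p)+\epsilon p\,,\qquad D^2_\xi J_n=\big(\delta D^2\ov W^n(p)+\epsilon I\big)^{-1}\,,\qquad\partial_sJ_n=\mu\delta\,\ov W^n(p)\,,
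\end{equation}
where $\delta=\delta(s)$. There are numbers $e_n\to0$, which we may assume to lie in $[0,1/2]$, such that
\begin{equation}\label{bounds}
J_n(\xi,s)\ge\frac\epsilon2|p|^2-e_n\,,\qquad J_n(\xi,s)\ge q|\xi|-1\,,\qquad J_n(0,s)\le e_n\,.
\end{equation}
The first bound follows from $p\cdot D\ov W^n(p)-\ov W^n(p)\ge-\ov W^n(0)$. For the second, use the competitor $q\xi/|\xi|$. For the third, note that the convex functions $\delta\ov W^n+\frac\epsilon2|\cdot|^2$ converge locally uniformly to a function that vanishes at $0$ and is at least $\frac\epsilon2|\cdot|^2$. Their minima are thus attained in the unit ball for large $n$ and tend to $0$, uniformly in $s$.

For $(x,t)\in Q_\tau$ define
\begin{equation}\label{infconv}
\phi_n(x,t)=\inf_{(y,s)\in\R^N\times(0,T)}\Big\{v_n(y,s)+J_n(x-y,s)+\frac M{\tau^2}(t-s)^2\Big\}\,.
\end{equation}
By \eqref{bounds}, every competitor $(y,s)$ that is at least as good as $(x,t)$ satisfies
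\begin{equation}\label{close}
|x-y|\le\eta\,,\qquad|t-s|\le\tau\,,\qquad|D_\xi J_n(x-y,s)|\le P\,.
\end{equation}
Hence the infimum is attained, and at a minimizer
\begin{equation}\label{sandwich}
v_n(y,s)-e_n\le\phi_n(x,t)\le v_n(x,t)+e_n\,.
\end{equation}
In case (I), \eqref{lip} and \eqref{kernel} give the sharper estimate
\begin{equation}\label{closer}
|x-y|\le(\ell-1)\delta(s)+\epsilon P\le\ell\,\delta(s)\,.
\end{equation}
Since $D_\xi^2J_n\le I/\epsilon$, the functions $\phi_n$ are semiconcave with a common constant. At points of differentiability, $D\phi_n=D_\xi J_n(x-y,s)$ and $\partial_t\phi_n=2M(t-s)/\tau^2$, so they are also equi-Lipschitz. Along a subsequence, $\phi_n\to\phi$ locally uniformly and $D_{x,t}\phi_n\to D_{x,t}\phi$ a.e. The limit is bounded, Lipschitz and semiconcave. Properties (a) and (b) follow from \eqref{close} and \eqref{sandwich}.

\smallskip
{\bf Step 3: The inequality satisfied by $\phi_n$.}
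Let $(x,t)$ be a point where $\phi_n$ has a second order expansion, and let $(y,s)$ be a minimizer in \eqref{infconv}. Write $\delta=\delta(s)$ and
\begin{equation*}
p=D\phi_n(x,t)\,,\quad X=D^2\phi_n(x,t)\,,\quad Z=D^2_\xi J_n(x-y,s)\,,\quad\lambda_n(x,t)=\K_n(x,p,X)\,.
\end{equation*}
Let $A_x=A_n(x,p)$, $A_y=A_n(y,p)$, and define $b_x$, $b_y$ likewise. Then
\begin{equation}\label{coef}
|b_x|\le c_a\ell\,,\qquad|b_x-b_y|\le c_a\ell^2\delta\,,\qquad\pm(A_x-A_y)\le\alpha c_a\ell\delta\,A_y\,.
\end{equation}
In case (H) all the terms in \eqref{coef} vanish. In case (I) we have used \eqref{lip}, \eqref{closer} and $|a_i(x)-a_i(y)|\le\alpha c_a|x-y|\,a_i(y)$.

Up to a constant, $J_n(\cdot-y,s)$ touches $\phi_n(\cdot,t)$ from above at $x$. Thus $X\le Z$, and \eqref{trace} and \eqref{kernel} yield
\begin{equation}\label{upper}
\lambda_n\le\alpha N/\delta+c_a\ell\le\Lambda\,.
\end{equation}

For any matrix $B$ and small $(e,\varsigma)\in\R^N\times\R$, the definition of $\phi_n$ gives
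\begin{equation*}
v_n(y+e,s+\varsigma)\ge\phi_n(x+Be,t+\varsigma)-J_n\big(x-y+(B-I)e,s+\varsigma\big)-\frac M{\tau^2}(t-s)^2\,,
\end{equation*}
with equality at $(0,0)$. At that point the right hand side has spatial gradient $p$, time derivative $\partial_t\phi_n-\mu\delta\ov W^n(p)$ and spatial Hessian
\begin{equation*}
Y=B^TXB-(B-I)^TZ(B-I)\,.
\end{equation*}
Since $v_n$ is a supersolution,
\begin{equation}\label{visc}
\partial_t\phi_n(x,t)\ge\mu\delta\,\ov W^n(p)+F_n\big(y,s,p,\K_n(y,p,Y)\big)\,.
\end{equation}
Given $\beta\in[0,2]$, we choose
\begin{equation*}
B=\beta A_y^{1/2}SA_y^{-1/2}\,,\qquad\text{where}\quad S=\big(A_y^{-1/2}A_xA_y^{-1/2}\big)^{1/2}\,.
\end{equation*}
Then $BA_yB^T=\beta^2A_x$ and $(B-I)A_y(B-I)^T\le\|\beta S-I\|^2A_y$. By \eqref{coef}, $\|S-I\|\le\|S^2-I\|\le\alpha c_a\ell\delta$. Moreover $Z\ge0$ and $\tr(A_yZ)\le\alpha N/\delta$. Consequently,
\begin{align*}
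\K_n(y,p,Y)&\ge\beta^2(\lambda_n-b_x)+b_y-\frac{\alpha N}\delta\big(|\beta-1|+2\alpha c_a\ell\delta\big)^2\\
&\ge\beta^2\lambda_n-3c_a\ell|\beta-1|-c_a\ell^2\delta-\frac{2\alpha N}\delta(\beta-1)^2-8\alpha^3Nc_a^2\ell^2\delta\,.
\end{align*}
As $3c_a\ell|\beta-1|\le(\beta-1)^2/\delta+3c_a^2\ell^2\delta$, we deduce from \eqref{visc} and the monotonicity of $F_n$ that
\begin{equation}\label{ineq-n}
\partial_t\phi_n(x,t)\ge\mu\delta\,\ov W^n(p)+F_n\Big(y,s,p,\ \beta^2\lambda_n-\frac{C_1}\delta(\beta-1)^2-C_2\delta\Big)
\end{equation}
for all $\beta\in[0,2]$.

\smallskip
{\bf Step 4: The vector field.}
Let $\z_n=D_pW^n(x,D\phi_n)$. For fixed $n$, let $\phi_n^j$ be mollifications of $\phi_n$. The functions $\Div D_pW^n(x,D\phi_n^j)=\K_n(x,D\phi_n^j,D^2\phi_n^j)$ are bounded above uniformly in $j$, by semiconcavity, and converge a.e. to $\lambda_n$. Fatou's lemma gives
\begin{equation}\label{div-n}
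-\int_{Q_\tau}\z_n\cdot D\zeta\le\int_{Q_\tau}\max\{\lambda_n,-\Lambda\}\,\zeta\qquad\text{for all }0\le\zeta\in C_0^\infty(Q_\tau)\,.
\end{equation}
The fields $\z_n$ are uniformly bounded because $|D\phi_n|\le P$. Along a subsequence they converge weakly$^*$ in $L^\infty$ to a field $\z$. For each $p'\in\R^N$,
\begin{equation*}
W^n(x,p')\ge W^n(x,D\phi_n)+\z_n\cdot(p'-D\phi_n)\,.
\end{equation*}
This inequality passes to the weak limit, since $D\phi_n\to D\phi$ boundedly and a.e. Letting $p'$ range over a countable dense set, we find that $\z\in\partial_pW(x,D\phi)$ a.e. Now define, pointwise,
\begin{equation*}
\lambda=\max\Big\{-\Lambda,\ \limsup_{n\to\infty}\lambda_n\Big\}\,.
\end{equation*}
By \eqref{upper}, $|\lambda|\le\Lambda$, and Fatou's lemma applied to \eqref{div-n} gives $\Div\z\le\lambda$. Hence $(\phi,\z,\lambda)$ is an upper triple.

\smallskip
{\bf Step 5: Proof of (c).}
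Fix a point $(x,t)$ where all the $\phi_n$ have a second order expansion and $D_{x,t}\phi_n\to D_{x,t}\phi$. Take a subsequence, depending on the point, along which $\lambda_n(x,t)$ tends to its upper limit and the minimizers converge to some $(y,s)$. Write $p=D\phi(x,t)$, $\lambda=\lambda(x,t)$ and $\delta=\delta(s)$. From \eqref{ineq-n},
\begin{equation}\label{ineq}
\phi_t(x,t)\ge\mu\delta\,\ov W(p)+F(y,s,p,\kappa_\beta)\,,\qquad\kappa_\beta=\beta^2\lambda-\frac{C_1}\delta(\beta-1)^2-C_2\delta\,.
\end{equation}
This holds for $\beta=0$ in any case, and for all $\beta\in[0,2]$ if $\lambda>-\Lambda$. Observe that $\kappa_0\ge-\Lambda/2$.

In case (H) we take $\mu=0$. Here $C_2=0$, so $\kappa_1=\lambda$. Using $\beta=1$ if $\lambda>-\Lambda$ and $\beta=0$ otherwise, we get $\phi_t\ge F(x,s,p,\lambda)$. Then (c) follows from \eqref{time}.

In case (I), put $\gamma=L\ell\delta$ and $R=2(C_1L\ell+C_2)$. We have $\delta\le\gamma\le1/2$ and, by \eqref{closer}, $L|x-y|\le\gamma$. There are three possibilities.
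\begin{enumerate}
\item If $\lambda=-\Lambda$, take $\beta=0$. Then $\kappa_\beta\ge\lambda+\gamma|\lambda|$.
\item If $\lambda>-\Lambda$ and $|\lambda|\ge R$, take $\beta=1+\gamma\sg\lambda$. Then
\begin{equation*}
\kappa_\beta\ge\lambda+\tfrac32\gamma|\lambda|-(C_1L\ell+C_2)\gamma\ge\lambda+\gamma|\lambda|\,.
\end{equation*}
\item If $\lambda>-\Lambda$ and $|\lambda|<R$, take $\beta=1$. Then $\kappa_\beta=\lambda-C_2\delta$, which equals $\lambda$ when $c_a=0$.
\end{enumerate}
We apply \eqref{F2} in the first two cases and \eqref{F1} in the third. In all of them,
\begin{equation*}
F(y,s,p,\kappa_\beta)\ge F(x,s,p,\lambda)-C_3\delta(1+|p|)\,,\qquad C_3=L\ell+(\ell+C_2)L_{R+C_2}\,.
\end{equation*}
The constant $C_3$ depends only on $W$ and $F$. Since $\ov W$ is convex and coercive, there is $\mu$ such that $C_3(1+|p|)\le\mu(1+\ov W(p))$ for all $p$. This is the value of $\mu$ used in Step 1. Now \eqref{ineq} gives $\phi_t\ge F(x,s,p,\lambda)-\mu\delta_0$, and (c) follows from $\mu\delta_0\le\eta/2$ and \eqref{time}.
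\end{pf}

\section{Existence of solution}

In this section we define solutions by testing with triples, and we obtain one as the limit of the regular problems.

\begin{Definition}\label{def-sol}
A bounded upper semicontinuous function $u$ on $\R^N\times[0,T)$ is a \textbf{subsolution} if
\begin{equation*}
\einf_Q\E[\phi,\lambda]\le0
\end{equation*}
for every open $Q\subset\R^N\times(0,T)$ and every upper triple $(\phi,\z,\lambda)$ on $Q$ such that the set of maximum points of $u-\phi$ in $Q$ is nonempty and compact.

A bounded lower semicontinuous function is a \textbf{supersolution} if the corresponding condition holds with lower triples, minimum points and $\esup_Q\E[\phi,\lambda]\ge0$.

A \textbf{solution} to \eqref{P} is a subsolution and supersolution $u$ such that $u(\cdot,0)=u_0$.
\end{Definition}

Since $Q$ can be shrunk, the condition only concerns a neighbourhood of the contact set. That set need not be a point, which reflects the nonlocal nature of the curvature on a facet.

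\begin{Theorem}\label{Teo-exist}
Let $(W,F)$ be admissible and $u_0\in BUC(\R^N)$. There exists a solution $U$ to \eqref{P} with the following property. Whenever $(W^n,F_n,u_0^n)\to(W,F,u_0)$ with $W^n$ regular, any corresponding Perron solutions converge to $U$ locally uniformly in $\R^N\times[0,T)$.
\end{Theorem}

\begin{pf}
{\bf Convergence.}
Let $u_n$ be such Perron solutions, and set $\ov u=\limsup^*u_n$ and $\un u=\liminf_*u_n$. By \eqref{initial},
\begin{equation}\label{initial2}
u_0(x)-\omega(t)\le\un u(x,t)\le\ov u(x,t)\le u_0(x)+\omega(t)\,.
\end{equation}
Suppose that $d=(\ov u-\un u)(x_0,t_0)>0$ at some point. Then $t_0>0$. Put $\gamma=d(T-t_0)/2$. For small $\eta$, we apply Proposition \ref{Prop-key} to $u_{n*}$ and its counterpart to $u_n^*$, with the same $\tau$. We obtain an upper triple $(\phi,\z_\phi,\lambda_\phi)$ and a lower triple $(\psi,\z_\psi,\lambda_\psi)$ on $Q_\tau$. The function $\tilde\phi=\phi+\gamma/(T-t)$ forms an upper triple with the same $\z_\phi$ and $\lambda_\phi$.

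By (a), $(\psi-\tilde\phi)(x_0,t_0)\ge d/2$. By (b), \eqref{initial2} and the uniform continuity of $u_0$, we have $\psi-\tilde\phi\le d/4$ for $t\le2\eta$, provided $\eta$ is small. The same holds for $t\ge T-2\eta$, because (b) bounds $\psi-\phi$ from above independently of $\eta$. Hence Lemma \ref{Lem-comp} applies and, together with (c), gives
\begin{equation*}
\gamma/T^2-\eta\le\einf_{Q_\tau}\E[\tilde\phi,\lambda_\phi]\le\esup_{Q_\tau}\E[\psi,\lambda_\psi]\le\eta\,.
\end{equation*}
This is false for small $\eta$. Therefore $\ov u=\un u=:U$ is continuous, $U(\cdot,0)=u_0$, and $u_n\to U$ locally uniformly. Interlacing two sequences shows that $U$ does not depend on the approximation.

\smallskip
{\bf The limit is a solution.}
Let $(\phi,\z,\lambda)$ be an upper triple on $Q$ such that the set of maximum points of $U-\phi$ is nonempty and compact. Take an open neighbourhood $Q'$ of this set with compact closure in $Q$. Then $\max_{\partial Q'}(U-\phi)<\max_{Q'}(U-\phi)$.

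Proposition \ref{Prop-key} provides lower triples $(\psi_\eta,\z_\eta,\lambda_\eta)$ with $\E[\psi_\eta,\lambda_\eta]\le\eta$. By (a) and (b), $\psi_\eta\to U$ uniformly on $\ov{Q'}$ as $\eta\to0$. For small $\eta$, Lemma \ref{Lem-comp} applies on $Q'$ and gives $\einf_{Q'}\E[\phi,\lambda]\le\eta$. Thus $U$ is a subsolution. By symmetry it is a supersolution.
\end{pf}

The approximating energies need not be regular.

\begin{Corollary}\label{Cor-stab}
Let $(W^j,F_j)$ and $(W,F)$ be admissible, and assume $(W^j,F_j,u_0^j)\to(W,F,u_0)$. Then the solutions $U_j$ given by Theorem \ref{Teo-exist} converge to $U$ locally uniformly in $\R^N\times[0,T)$.
\end{Corollary}

\begin{pf}
By Theorem \ref{Teo-exist}, for each $j$ there are a regular $\tilde W^j$ and a Perron solution $u_j$ for $(\tilde W^j,F_j,u_0^j)$ such that $|\tilde W_i^j-W_i^j|\le1/j$ on $\{|p|\le j\}$ and $|u_j-U_j|\le1/j$ on $\{|x|\le j,\ t\le T-1/j\}$. Since $(\tilde W^j,F_j,u_0^j)\to(W,F,u_0)$, the same theorem gives $u_j\to U$.
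\end{pf}

\section{Uniqueness and comparison}

As in \cite[Section 6]{LS}, we compare an arbitrary solution with the one obtained by approximation, which supplies the test functions.

\begin{Theorem}\label{Teo-unic}
Let $(W,F)$ be admissible. Let $u$ be a subsolution and $v$ a supersolution such that $u(\cdot,0)\le u_0\le v(\cdot,0)$ for some $u_0\in BUC(\R^N)$. Then $u\le v$ in $\R^N\times[0,T)$. In particular, \eqref{P} has exactly one solution.
\end{Theorem}

\begin{pf}
By symmetry it suffices to prove that $u\le U$, where $U$ is given by Theorem \ref{Teo-exist}. We first raise the datum near infinity, to make the contact sets compact. For $R\ge M>0$, let $U_R$ be the solution given by Theorem \ref{Teo-exist} for
\begin{equation*}
u_0^R(x)=u_0(x)+M\min\{1,|x|/R\}\,.
\end{equation*}
These data have a modulus of continuity independent of $M$ and $R$. By Proposition \ref{Prop-perron}, $U_R\ge u_0^R-\omega(t)$ with $\omega$ independent of $M$ and $R$. We can thus fix $M$ so that $U_R\ge\sup u$ on $\{|x|\ge R\}$ for every $R\ge M$.

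Suppose that $d=(u-U_R)(x_0,t_0)>0$. Then $t_0>0$, and we put $\gamma=d(T-t_0)/2$. For $\eta<1$, apply Proposition \ref{Prop-key} to the approximations of $U_R$. We obtain an upper triple $(\phi,\z,\lambda)$ on $Q_\tau$. Let $\tilde\phi=\phi+\gamma/(T-t)$. By (a), $(u-\tilde\phi)(x_0,t_0)\ge d/2$. On the other hand, for small $\eta$, (b) implies that $u-\tilde\phi\le d/4$ in each of the regions
\begin{equation*}
\{|x|\ge R+1\}\,,\qquad\{t\ge T-2\eta\}\,,\qquad\{|x|\le R+1,\ t\le2\eta\}\,.
\end{equation*}
In the last one we use $U_R\ge u_0-\omega(t)$, the upper semicontinuity of $u$ and $u(\cdot,0)\le u_0$. Hence the set of maximum points of $u-\tilde\phi$ in $Q_\tau$ is nonempty and compact. Definition \ref{def-sol} and (c) give $\gamma/T^2-\eta\le0$, which is false for small $\eta$.

Therefore $u\le U_R$. By Corollary \ref{Cor-stab}, $U_R\to U$ as $R\to\infty$, and so $u\le U$.
\end{pf}

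Adding a constant to a solution gives a solution, so we obtain a contraction estimate.

\begin{Corollary}
Solutions $u$ and $v$ with data $u_0,v_0\in BUC(\R^N)$ satisfy
\begin{equation*}
\sup_{\R^N\times[0,T)}(u-v)\le\sup_{\R^N}(u_0-v_0)\,.
\end{equation*}
\end{Corollary}

If the pair is admissible for every $T>0$, uniqueness yields a solution on $\R^N\times[0,\infty)$.

\section{The level set flow}

We turn to the law \eqref{law}. In this section and the next one, the admissible pair has the form
\begin{equation}\label{geom}
W=\sigma(x,p)=\sum_ia_i(x)\sigma_i(p)\,,\qquad F(x,t,p,\kappa)=|p|\,g\Big(x,t,\frac p{|p|},\kappa\Big)\,,
\end{equation}
with $F=0$ for $p=0$. The $\sigma_i$ are positively one-homogeneous and $\sum_i\sigma_i(p)>0$ for $p\ne0$. The following result shows that the evolution of a set does not depend on the function chosen to describe it.

\begin{Theorem}\label{Teo-geom}
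Let $u$ and $v$ be the solutions with continuous data $u_0$ and $v_0$, each constant outside a ball. If $\{u_0\le0\}\subset\{v_0\le0\}$, then
\begin{equation*}
\{u(\cdot,t)\le0\}\subset\{v(\cdot,t)\le0\}\qquad\text{for all }t\in[0,T)\,.
\end{equation*}
The same statement holds for the open sublevel sets.
\end{Theorem}

\begin{pf}
We first check that $\Theta(u)$ is a solution for every smooth increasing diffeomorphism $\Theta$ of $\R$. Let $(\phi,\z,\lambda)$ be an upper triple such that $\Theta(u)-\phi$ attains its maximum exactly on a compact set. We may assume that this maximum is $0$. Put $\hat\phi=\Theta^{-1}(\phi)$. Then $(\hat\phi,\z,\lambda)$ is an upper triple, because $\partial_p\sigma$ is zero-homogeneous, and $u-\hat\phi$ has the same maximum points. Moreover,
\begin{equation*}
\E[\phi,\lambda]=\Theta'(\hat\phi)\,\E[\hat\phi,\lambda]\,,
\end{equation*}
and the factor lies between two positive constants. Thus $\Theta(u)$ is a subsolution, and similarly a supersolution.

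Fix $\epsilon>0$. The map $(u_0,v_0)$ has compact range, so there is $\gamma>0$ such that $v_0\le\epsilon$ on $\{u_0\le\gamma\}$. Choose $\Theta$ with $\Theta\ge\epsilon$ on the range of $u_0$, $\Theta(0)=2\epsilon$ and $\Theta(\gamma)\ge\max v_0$. Then $v_0\le\Theta(u_0)$, and Theorem \ref{Teo-unic} gives $v\le\Theta(u)$. Hence $v\le2\epsilon$ on $\{u\le0\}$, and we let $\epsilon\to0$. For open sublevel sets, apply the symmetric argument to the inclusion $\{v_0\ge0\}\subset\{u_0\ge0\}$.
\end{pf}

For smooth anisotropies we recover the classical level set flow.

\begin{Proposition}\label{Prop-cons}
Assume that $\sigma_i\in C^2(\R^N\setminus\{0\})$ and $|g|\le C(1+|\kappa|)$. Then the solution to \eqref{P} is a viscosity solution in the sense of \cite{CGG}.
\end{Proposition}

\begin{pf}
For $p\ne0$, let $\mathcal F(x,t,p,X)$ be the right hand side of the level set equation. Let $\mathcal F_n$ be that of \eqref{Pn}, with $F_n=F$ and $W^n$ given by \eqref{moll}. Then $\mathcal F_n\to\mathcal F$ locally uniformly in $\{p\ne0\}$. For $|p|\le1$ we have $|p||D^2W_i^n(p)|\le C$, and so $|\mathcal F_n|\le C(|p|+\|X\|)$. Theorem \ref{Teo-exist} and the usual stability argument give two conclusions at a local maximum of $u-\varphi$, with $\varphi$ smooth. If $D\varphi\ne0$, then $\varphi_t\le\mathcal F(x,t,D\varphi,D^2\varphi)$. If $D\varphi=0$ and $D^2\varphi=0$, then $\varphi_t\le0$.

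The remaining case follows from an argument of Barles and Georgelin \cite{BG}. Near a strict local maximum of $u-\varphi$, let $(x_j,y_j,t_j)$ maximize $u(x,t)-\varphi(y,t)-j|x-y|^4$. We evaluate the derivatives of $\varphi$ at $(y_j,t_j)$. If $D\varphi\ne0$, testing with a translate of $\varphi$ gives $\varphi_t\le\mathcal F(x_j,t_j,D\varphi,D^2\varphi)$. If $D\varphi=0$, then $x_j=y_j$ and $D^2\varphi\ge0$, and testing with $\varphi(y_j,t)+j|x-y_j|^4$ gives $\varphi_t\le0\le\mathcal F^*(x_j,t_j,0,D^2\varphi)$. Letting $j\to\infty$, we obtain $\varphi_t\le\mathcal F^*$ at the maximum point. The other inequality is symmetric.
\end{pf}

\begin{Remark}\rm
For laws with linear growth in $\kappa$, Proposition \ref{Prop-cons} and Corollary \ref{Cor-stab} show that our solution is the limit of classical level set flows along any smooth approximation of the anisotropy. The flows of the two earlier theories are also limits of this kind, by \cite{GP2} and \cite{CMNP2}. They therefore agree with ours wherever those approximation results and our hypotheses both apply.
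\end{Remark}

\section{Minimizing movements}

This section shows that the solution is also the limit of the variational time discretization. Assume that in \eqref{geom}
\begin{equation*}
F(x,t,p,\kappa)=\mob(p)\,G(x,t,\kappa)\,,
\end{equation*}
where $\mob$ is a norm with dual norm $\mob^\circ$, and each $G(x,t,\cdot)$ is an increasing homeomorphism of $\R$ with inverse $\Gamma(x,t,\cdot)$. For a bounded set $E$ of finite perimeter, with reduced boundary $\partial^*E$ and outer normal $\nu_E$, put
\begin{equation*}
\Per_\sigma(E)=\int_{\partial^*E}\sigma(x,\nu_E)\,d\h\,,\qquad d_E(x)=\einf_{y\in E}\mob^\circ(x-y)-\einf_{y\notin E}\mob^\circ(x-y)\,.
\end{equation*}
The signed distance $d_E$ makes sense for any bounded measurable set. Inclusions are understood up to null sets.

Given $h>0$ and a bounded measurable set $E_0$, for $0<kh<T$ let $E_k$ be any minimizer, among bounded sets of finite perimeter, of
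\begin{equation}\label{ATW}
\Per_\sigma(E)-\int_Ef_k\,dx\,,\qquad f_k(x)=\Gamma\Big(x,kh,-\frac{d_{E_{k-1}}(x)}h\Big)\,.
\end{equation}
If $|E_{k-1}|=0$ we set $E_k=\emptyset$. The function $f_k$ is continuous and tends to $-\infty$ at infinity. Hence minimizers exist by the direct method, and they are bounded by the usual comparison with $E\cap B_R$. We write $E^h(t)=E_k$ for $kh\le t<(k+1)h$.

\begin{Theorem}\label{Teo-ATW}
Let $u$ be the solution to \eqref{P}, and assume $\{u_0<0\}\subset E_0\subset\{u_0\le0\}$. Let $K^-\subset\{u<0\}$ and $K^+\subset\{u>0\}$ be compact subsets of $\R^N\times[0,T)$. Then, for all small $h$, all choices of minimizers and all $t$,
\begin{equation*}
\{x:(x,t)\in K^-\}\subset E^h(t)\subset\{x:(x,t)\notin K^+\}\,.
\end{equation*}
In particular, if $\{u=0\}$ has measure zero in $\R^N\times(0,T)$, then $\chi_{E^h}\to\chi_{\{u<0\}}$ in $L^1_{loc}(\R^N\times[0,T))$.
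\end{Theorem}

\begin{pf}
Choose $\epsilon>0$ with $u\le-3\epsilon$ on $K^-$. Let $(\phi,\z,\lambda)$ be an upper triple given by Proposition \ref{Prop-key} for the approximations of $u$, so that $\phi\le u$. Put $\Phi=\phi+\epsilon+2\eta t$.

For almost every $t$, the following hold on the slice at time $t$: $\Div\z\le\lambda$ in $\mathcal D'(\R^N)$, and for a.e. $x$ the function $\Phi$ is differentiable at $(x,t)$, $\z\in\partial_p\sigma(x,D\Phi)$ and (c) is satisfied. Given $h$, choose $\vartheta\in(\tau,2\tau)$ such that all the times $t_k=kh+\vartheta<T-\tau$ have this property. Write $\Phi_k$, $\z_k$, $\lambda_k$ for the slices at $t_k$. By (c) with $t'=kh$,
\begin{equation}\label{strict}
\Phi_t(x,t_k)\ge\mob(D\Phi_k)\,G(x,kh,\lambda_k)+\eta\qquad\text{for a.e. }x\,.
\end{equation}
Fix $\eta$ small. Then $\Phi_0\ge u_0$ by (b) and \eqref{initial2}, so $\{\Phi_0<0\}\subset E_0$. Moreover, if $h\le\eta$, $(x,t)\in K^-$ and $kh\le t<(k+1)h$, then $t_k<T-\tau$ and $\Phi_k(x)<0$, by the continuity of $u$. The first inclusion will follow once we prove, for small $h$, that
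\begin{equation}\label{induction}
\{\Phi_{k-1}<0\}\subset E_{k-1}\quad\Longrightarrow\quad\{\Phi_k<0\}\subset E_k\,.
\end{equation}

\smallskip
{\bf Step 1: $f_k>\lambda_k$ a.e. in $\{\Phi_k<0\}$.}
Fix $\eta'>0$ with $\eta'\|\mob(D\Phi)\|_\infty\le\eta/2$. Let $x$ be a point where $\Phi_k(x)<0$ and \eqref{strict} holds. Put $p=D\Phi_k(x)$ and $q=G(x,kh,\lambda_k(x))+\eta'$. The number $q$ is bounded independently of $x$, $k$ and $h$. If $\mob^\circ(y-x)\le h|q|$, semiconcavity and \eqref{strict} give, for small $h$,
\begin{equation*}
\Phi_{k-1}(y)\le\Phi_k(x)+p\cdot(y-x)-h\,\Phi_t(x,t_k)+Ch^2<p\cdot(y-x)-h\,\mob(p)\,q\,.
\end{equation*}
If $q>0$, the right hand side is non-positive for all such $y$. If $q\le0$, it vanishes for at least one such $y$. Since $\{\Phi_{k-1}<0\}$ is open and contained in $E_{k-1}$, in both cases $d_{E_{k-1}}(x)\le-hq$. This gives $f_k(x)>\lambda_k(x)$. It also shows that $\{\Phi_k<0\}$ is bounded, and that it is empty when $|E_{k-1}|=0$.

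\smallskip
{\bf Step 2: Calibration.}
Let $E=E_k$ and $\rho=\max\{-\Phi_k,0\}$, a Lipschitz function with compact support. Compare $E$ with $E\cup\{\rho>c\}$ in \eqref{ATW} and integrate over $c>0$. The formula for the reduced boundary of a union \cite[Theorem 16.3]{Ma} and the coarea formula give
\begin{equation}\label{minimal}
\begin{aligned}
\int_{\R^N\setminus E}f_k\,\rho\,dx&\le\int_0^\infty\big[\Per_\sigma(E\cup\{\rho>c\})-\Per_\sigma(E)\big]\,dc\\
&=\int_{\R^N\setminus E}\sigma(x,-D\rho)\,dx-\int_{\partial^*E}\rho\,\sigma(x,\nu_E)\,d\h\,.
\end{aligned}
\end{equation}
By homogeneity, $-\z_k\cdot D\rho=\sigma(x,-D\rho)$ and $\z_k\cdot\xi\le\sigma(x,\xi)$ for all $\xi$. Let $\chi_j$ be mollifications of $\chi_E$. Testing $\Div\z_k\le\lambda_k$ with $\rho(1-\chi_j)$, we find
\begin{equation*}
\int\lambda_k\,\rho\,(1-\chi_j)\,dx\ge\int(1-\chi_j)\,\sigma(x,-D\rho)\,dx-\int\rho\,\sigma(x,-D\chi_j)\,dx\,.
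\end{equation*}
By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}, the right hand side converges to the last line of \eqref{minimal}. Hence $\int_{\R^N\setminus E}(f_k-\lambda_k)\rho\,dx\le0$. Step 1 now forces $\rho=0$ a.e. outside $E$, which is \eqref{induction}.

\smallskip
{\bf Step 3: The second inclusion.}
We use a lower triple $(\psi,\z,\lambda)$ and $\Psi=\psi-\epsilon-2\eta t$, where $u\ge3\epsilon$ on $K^+$. Assume that $E_{k-1}\subset\{\Psi_{k-1}\le0\}$. Step 1, with the inequalities reversed, gives $f_k<\lambda_k$ a.e. in $\{\Psi_k>0\}$. Let $E=E_k$ and $\rho=\max\{\Psi_k,0\}$. We compare $E$ with $E\cap\{\rho<c\}$, and we test $\Div\z_k\ge\lambda_k$ with the compactly supported function $\rho\chi_j$. As in Step 2,
\begin{equation*}
-\int_Ef_k\,\rho\,dx\le\int_E\sigma(x,D\rho)\,dx-\int_{\partial^*E}\rho\,\sigma(x,\nu_E)\,d\h\le-\int_E\lambda_k\,\rho\,dx\,.
\end{equation*}
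Thus $E_k\subset\{\Psi_k\le0\}$, and we conclude by induction.
\end{pf}

The set $\{u=c\}$ has positive measure for at most countably many $c$. For every other $c$ such that $\{u_0\le c\}$ is bounded, the scheme starting from this set has therefore a unique limit.

\section{Facets of variable orientation}

In \eqref{W}, the set of slopes at which $W(x,\cdot)$ is singular does not depend on $x$. Definitions \ref{def-triple} and \ref{def-sol} make sense without this restriction, but existence may then fail, even if the singular directions vary smoothly.

Let $N=2$, $r=|x|$, and let $e_r,e_\theta$ be the polar frame. Take a smooth compactly supported field $\mathbf b$ such that $\mathbf b=e_\theta+5(r-1)e_r$ in the annulus $\mathcal A=\{3/4\le r\le5/4\}$.

\begin{Proposition}
Let $W(x,p)=|p|+|\mathbf b(x)\cdot p|$ and $F=|p|\kappa$. If $u_0=r-1$ in $\mathcal A$, then \eqref{P} has no solution in the sense of Definition \ref{def-sol}, for any $T>0$.
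\end{Proposition}

\begin{pf}
In $\mathcal A\setminus\{r=1\}$, the field $\z=e_r+\sg(r-1)\,\mathbf b$ belongs to $\partial_pW(x,se_r)$ for every $s\ge0$. It satisfies
\begin{equation*}
\Div\z=\frac6r-10\le-2\quad\text{if }r<1\,,\qquad\Div\z=10-\frac4r\ge2\quad\text{if }r>1\,.
\end{equation*}
So circles on both sides are driven into the unit circle in finite time.

Suppose that $u$ is a solution, which is continuous by definition. Choose $0<\epsilon<\min\{1/16,T/2\}$ such that, for $t\le2\epsilon$, we have $u<-\epsilon$ on $\{r=3/4\}$ and $u>\epsilon$ on $\{r=5/4\}$. Fix $t_1\in(0,2\epsilon)$ and $\gamma>0$. On $Q=\{3/4<r<1\}\times(0,t_1)$ consider
\begin{equation*}
\phi=-\epsilon+C\big((r-1+2\epsilon-t)^+\big)^2+\frac\gamma{t_1-t}\,.
\end{equation*}
For large $C$, independent of $\gamma$, we have $u<\phi$ at $t=0$, at $r=3/4$ and at $r=1$. If $u-\phi$ were positive somewhere, its maximum points would form a nonempty compact subset of $Q$. Near that set $(\phi,\z,-2)$ is an upper triple, and
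\begin{equation*}
\E[\phi,-2]=|D\phi|+\frac\gamma{(t_1-t)^2}\ge\frac\gamma{t_1^2}\,,
\end{equation*}
which contradicts Definition \ref{def-sol}. Hence $u\le\phi$. Letting $\gamma\to0$ and then $t_1\to2\epsilon$, we find that $u\le-\epsilon$ on $\{r=1-2\epsilon+t\}$ for $t<2\epsilon$. By continuity, $u(\cdot,2\epsilon)\le-\epsilon$ on the unit circle.

The same argument in $\{1<r<5/4\}$, with the lower triple formed by
\begin{equation*}
\psi=\epsilon-C\big((1+2\epsilon-t-r)^+\big)^2-\frac\gamma{t_1-t}\,,
\end{equation*}
the field $\z$ and $\lambda=2$, gives $u(\cdot,2\epsilon)\ge\epsilon$ on the unit circle. This is a contradiction.
\end{pf}

\begin{thebibliography}{99}

\bibitem{ATW} F. Almgren, J. E. Taylor and L. Wang, \emph{Curvature-driven flows: a variational approach}, SIAM J. Control Optim. 31 (1993), 387--438.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

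\bibitem{AG} S. Angenent and M. E. Gurtin, \emph{Multiphase thermomechanics with interfacial structure 2. Evolution of an isothermal interface}, Arch. Rational Mech. Anal. 108 (1989), 323--391.

\bibitem{BG} G. Barles and C. Georgelin, \emph{A simple proof of convergence for an approximation scheme for computing motions by mean curvature}, SIAM J. Numer. Anal. 32 (1995), 484--500.

\bibitem{BCCN} G. Bellettini, V. Caselles, A. Chambolle and M. Novaga, \emph{Crystalline mean curvature flow of convex sets}, Arch. Ration. Mech. Anal. 179 (2006), 109--152.

\bibitem{BN} G. Bellettini and M. Novaga, \emph{Approximation and comparison for nonsmooth anisotropic motion by mean curvature in $\R^N$}, Math. Models Methods Appl. Sci. 10 (2000), 1--10.

\bibitem{CS} P. Cannarsa and C. Sinestrari, \emph{Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control}, Birkh\"auser, 2004.

\bibitem{CDM} A. Chambolle, D. De Gennaro and M. Morini, \emph{Minimizing movements for anisotropic and inhomogeneous mean curvature flows}, Adv. Calc. Var. 17 (2024).

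\bibitem{CMNP1} A. Chambolle, M. Morini, M. Novaga and M. Ponsiglione, \emph{Existence and uniqueness for anisotropic and crystalline mean curvature flows}, J. Amer. Math. Soc. 32 (2019), 779--824.

\bibitem{CMNP2} A. Chambolle, M. Morini, M. Novaga and M. Ponsiglione, \emph{Generalized crystalline evolutions as limits of flows with smooth anisotropies}, Anal. PDE 12 (2019), 789--813.

\bibitem{CMP} A. Chambolle, M. Morini and M. Ponsiglione, \emph{Existence and uniqueness for a crystalline mean curvature flow}, Comm. Pure Appl. Math. 70 (2017), 1084--1114.

\bibitem{CGG} Y.-G. Chen, Y. Giga and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991), 749--786.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

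\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991), 635--681.

\bibitem{GG1} M.-H. Giga and Y. Giga, \emph{Evolving graphs by singular weighted curvature}, Arch. Rational Mech. Anal. 141 (1998), 117--198.

\bibitem{GG2} M.-H. Giga and Y. Giga, \emph{Generalized motion by nonlocal curvature in the plane}, Arch. Ration. Mech. Anal. 159 (2001), 295--333.

\bibitem{GGP} M.-H. Giga, Y. Giga and N. Po\v z\'ar, \emph{Periodic total variation flow of non-divergence type in $\R^n$}, J. Math. Pures Appl. 102 (2014), 203--233.

\bibitem{Gi} Y. Giga, \emph{Surface Evolution Equations. A Level Set Approach}, Birkh\"auser, 2006.

\bibitem{GP1} Y. Giga and N. Po\v z\'ar, \emph{A level set crystalline mean curvature flow of surfaces}, Adv. Differential Equations 21 (2016), 631--698.

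\bibitem{GP2} Y. Giga and N. Po\v z\'ar, \emph{Approximation of general facets by regular facets with respect to anisotropic total variation energies and its application to crystalline mean curvature flow}, Comm. Pure Appl. Math. 71 (2018), 1461--1491.

\bibitem{GP3} Y. Giga and N. Po\v z\'ar, \emph{Viscosity solutions for the crystalline mean curvature flow with a nonuniform driving force term}, SN Partial Differ. Equ. Appl. 1 (2020), article 39.

\bibitem{GP4} Y. Giga and N. Po\v z\'ar, \emph{Motion by crystalline-like mean curvature: a survey}, Bull. Math. Sci. 12 (2022), 2230004.

\bibitem{Is} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. 38 (1995), 101--120.

\bibitem{Je} R. Jensen, \emph{The maximum principle for viscosity solutions of fully nonlinear second order partial differential equations}, Arch. Rational Mech. Anal. 101 (1988), 1--27.

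\bibitem{JJ} V. Julin and P. Juutinen, \emph{A new proof for the equivalence of weak and viscosity solutions for the $p$-Laplace equation}, Comm. Partial Differential Equations 37 (2012), 934--946.

\bibitem{LL} J.-M. Lasry and P.-L. Lions, \emph{A remark on regularization in Hilbert spaces}, Israel J. Math. 55 (1986), 257--266.

\bibitem{LS} M. Latorre and S. Segura de Le\'on, \emph{The inhomogeneous Total Variation Flow with $L^1$-data}, arXiv:2603.23035 (2026).

\bibitem{LSt} S. Luckhaus and T. Sturzenhecker, \emph{Implicit time discretization for the mean curvature flow equation}, Calc. Var. Partial Differential Equations 3 (1995), 253--271.

\bibitem{Ma} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{Ta} J. E. Taylor, \emph{Constructions and conjectures in crystalline nondifferential geometry}, in: Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52, Longman, 1991, 321--336.

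\end{thebibliography}

\end{document}
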